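\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib,algorithm}

\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\title{The Minimax Rate of Covariance Estimation\\ from Sparse Functional Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the minimax rate for estimating the covariance function of a random curve from $n$ subjects, each observed with noise at $m$ random times. Established methods smooth products of observations as in bivariate regression. For a twice differentiable covariance and bounded $m$, their integrated squared error is of order $n^{-2/3}$. We show that this is not optimal: the minimax rate is $n^{-12/17}$. The gain comes from positive semidefiniteness and needs no assumption on the rank, eigenvalues or eigenfunctions. Our estimator splits the covariance into blocks by sieve projections in both arguments and applies a separate nuclear-norm penalty to each block. We prove upper and lower bounds that match up to constants for every smoothness, every dimension of the domain and every $m$, and we show that linear smoothers cannot improve on the classical rate. The same estimator removes the logarithmic factor from the known rate for processes with Sobolev-smooth paths. We also treat an unknown mean, design density and smoothness.
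\end{abstract}

\section{Introduction}

Longitudinal studies typically record each subject at a handful of irregular times. Functional data analysis regards these records as noisy snapshots of random curves. Its main tools, from principal components to the prediction of individual trajectories, start from an estimate of the covariance function of the curves. How accurately that function can be estimated is therefore one of the basic questions of the field.

The standard model is
\begin{equation}\label{eq:model}
Y_{ij}=X_i(T_{ij})+\epsilon_{ij},\qquad i\le n,\quad j\le m,
\end{equation}
where the $X_i$ are independent copies of a process $X$ with covariance $C$, and the $T_{ij}$ are random times. If $X$ is centered and $j\ne j'$, then $Y_{ij}Y_{ij'}$ is unbiased for $C(T_{ij},T_{ij'})$. The usual estimator smooths these products over the square \citep{YMW05,HMW06,LH10}. When $C$ has bounded second derivatives, its squared $L^2$ error is of order
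\[
(nm^2)^{-2/3}+n^{-1}
\]
\citep{ZW16}. For bounded $m$ this is $n^{-2/3}$, the optimal rate of bivariate regression \citep{Stone82}, which has long served as the benchmark.

The lower bound for bivariate regression does not carry over, however, because the surfaces used to prove it are not covariance functions. What carries over is the univariate bound $(nm)^{-4/5}+n^{-1}$ \citep[cf.][]{HMW06,CY11}. To our knowledge, it has remained open where the minimax rate lies between the two.

One line of work assumes smoothness of the paths instead. For paths in a Sobolev space of order $\alpha$, \citet{CY10} obtain the rate $(\log n/(nm))^{2\alpha/(2\alpha+1)}+n^{-1}$, and \citet{WZ19} study positive semidefinite and trace-norm-regularized estimators in the same framework. This leaves a logarithmic gap to the univariate rate. It also does not resolve the question above. Two derivatives of $C$ give only one derivative of $X$, and $\alpha=1$ leads back to the exponent $2/3$.

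A second line, closest to ours in method, assumes low rank. \citet{KLT16} combine a sieve with a nuclear-norm penalty to estimate a smooth covariance of low rank from curves observed in white noise. \citet{KR13} treat smooth low-rank kernels on graphs. Their gains are driven by the rank, which is unrestricted here.

We close both gaps with an idea from matrix estimation with side information. \citet{ACY26} project a noisy matrix onto sieve spaces built from row and column covariates, which gives the four blocks
\begin{equation}\label{eq:four}
P_1YP_2,\qquad P_1YP_2^\perp,\qquad P_1^\perp YP_2,\qquad P_1^\perp YP_2^\perp .
\end{equation}
The operator norm of the noise in a block depends on the dimensions of that block. They therefore give each block its own nuclear-norm penalty and add the results; \citet{LAK21} use a related decomposition. In our problem the observation time is the covariate on both sides, and we apply the split \eqref{eq:four} at every dyadic scale.

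This helps because a covariance function is positive semidefinite. The nuclear norm of each block is then controlled by the traces of two diagonal blocks, and these traces are small when $C$ is smooth. For a covariance of H\"older smoothness $\beta$ on $[0,1]^2$, we show that the minimax risk is of order
\[
(nm^2)^{-\frac{2\beta(\beta+1)}{2\beta^2+4\beta+1}}+(nm)^{-\frac{2\beta}{2\beta+1}}+n^{-1}.
\]
For $\beta=2$ the first exponent is $12/17$. For Sobolev paths we obtain the univariate rate with no logarithm.

Section \ref{sec:model} describes the estimator. Section \ref{sec:asymp} gives the upper bound, the matching lower bound and the limitation of linear smoothers. Section \ref{sec:ext} treats an unknown mean, design density and smoothness. Proofs are in the appendix.

\section{Model and Estimation}\label{sec:model}

We study \eqref{eq:model} on the domain $[0,1]^d$, with $m\ge2$, and write $N=nm^2$. Until Section \ref{sec:ext}, $X$ is centered and the times are uniform. The symbol $\norm{\cdot}$ denotes the $L^2$ norm of a function and $|\cdot|$ the Euclidean norm of a vector. For matrices, $\norm{\cdot}_F$, $\norm{\cdot}_{\op}$, $\norm{\cdot}_*$ and $\norm{\cdot}_p$ are the Frobenius, operator, nuclear and Schatten-$p$ norms. We write $(f\otimes h)(t,t')=f(t)h(t')$. Constants implicit in $\lesssim$, $\gtrsim$ and $\asymp$ never depend on $n$ or $m$.

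A function belongs to $\calH^\beta(L)$ if its partial derivatives of order at most $\lceil\beta\rceil-1$ are bounded by $L$, and those of order $\lceil\beta\rceil-1$ are H\"older with exponent $\beta-\lceil\beta\rceil+1$ and constant $L$. Let $H^\alpha$ be the $L^2$-Sobolev space of order $\alpha$. We consider three smoothness conditions, each summarized by a path index $\rho$ and a kernel index $s$:
\begin{center}
\begin{tabular}{lll}
(H) & $C\in\calH^\beta(L)$ with $\beta>0$, & $(\rho,s)=(\beta/(2d),\,\beta/d)$;\\
(S) & $\E\norm{X}_{H^\alpha}^2\le L$ with $\alpha>0$, & $(\rho,s)=(\alpha/d,\,\alpha/d)$;\\
(HS) & both conditions, with $\beta/2\le\alpha\le\beta$, & $(\rho,s)=(\alpha/d,\,\beta/d)$.
\end{tabular}
\end{center}
In every case $s/2\le\rho\le s$. Define
\begin{equation}\label{eq:rate}
\kappa=\frac{2(s-\rho)}{1+2\rho}\in[0,1),\qquad
r_{n,m}=N^{-\frac{2s}{2s+1+\kappa}}+(nm)^{-\frac{2s}{2s+1}}+n^{-1}.
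\end{equation}

\paragraph{Estimation.}
Fix an integer $q\ge sd$. Let $V_a$ be the space of functions that are polynomials of degree less than $q$ on each dyadic cube of side $2^{-a}$, with $V_{-1}=\{0\}$. Put $J_a=2^{ad}$. Let the vector $\phi_a(t)$ list an orthonormal basis of $V_a\ominus V_{a-1}$. It has $O(J_a)$ entries. Also $|\phi_a(t)|^2\lesssim J_a$, because the projection kernel of $V_a$ is $O(J_a)$ on the diagonal. The blocks of $C$ are
\[
\Theta_{ab}=\iint\phi_a(t)\,C(t,t')\,\phi_b(t')^\top\,dt\,dt' .
\]
Fix $p>2+1/\rho$. For $a\le b$, define
\begin{equation}\label{eq:tau}
\nu_{ab}=(J_aJ_b)^{-\rho},\quad
v_{ab}=J_a\Big(\frac{J_b}{N}\Big)^{p/2}\max\Big\{1,\frac{J_a}{n}\Big\}^{p/2-1},\quad
\tau_{ab}=\tau_{ba}=\Big(\frac{v_{ab}}{\nu_{ab}}\Big)^{\frac1{p-1}} .
\end{equation}

\begin{algorithm}[h]
\caption{Estimation procedure}\label{alg:main}
\smallskip
\textbf{Step 1:} Let $\bar a$ be the largest integer with $J_{\bar a}\le\min\{N^{1/(2s+1+\kappa)},(nm)^{1/(2s+1)}\}$. For $a,b\le\bar a$, compute
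\[
\widetilde\Theta_{ab}=\frac1{nm(m-1)}\sum_{i}\sum_{j\ne j'}Y_{ij}Y_{ij'}\,\phi_a(T_{ij})\phi_b(T_{ij'})^\top .
\]
\textbf{Step 2:} Penalize each block separately:
\[
\widehat\Theta_{ab}=\arg\min_{\Gamma}\ \|\widetilde\Theta_{ab}-\Gamma\|_F^2+2\tau_{ab}\norm{\Gamma}_* .
\]
\textbf{Step 3:} Form the symmetric kernel $\sum_{a,b\le\bar a}\phi_a(t)^\top\widehat\Theta_{ab}\phi_b(t')$. Set its negative eigenvalues to zero and call the result $\widehat C$.
\smallskip
\end{algorithm}

Step 2 soft-thresholds the singular values of $\widetilde\Theta_{ab}$ at $\tau_{ab}$, so the estimator is computable in polynomial time. In \eqref{eq:tau}, $\nu_{ab}$ bounds the nuclear norm of the signal, and $v_{ab}$ bounds the $p$th Schatten moment of the main noise term. For $J_a\le n$, the threshold is the noise level $\sqrt{J_b/N}$ of the block times a mild correction for having only finitely many moments.

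An informal calculation shows where the exponent comes from. Take $d=1$, $\beta=2$, $m=2$ and $a\le b$. Keeping a block costs $J_aJ_b/n$, and dropping it costs $J_b^{-4}$. These two options alone give $n^{-2/3}$. Thresholding is a third option, whose cost is the nuclear norm times the noise level, $(J_aJ_b)^{-1}\sqrt{J_b/n}$. The smallest of the three costs peaks at
\[
J_a=n^{2/17},\qquad J_b=n^{3/17},
\]
where it equals $n^{-12/17}$. The hardest block is thus rectangular, and separate penalties matter. The analogous calculation with one common threshold gives only the exponent $20/29$.

\section{Asymptotic Results}\label{sec:asymp}

We use three assumptions, with a fixed constant $L\ge1$.

\begin{assumption}[Sampling and noise]\label{asp:noise}
The processes $X_i$ are independent copies of a jointly measurable centered process $X$. The times $T_{ij}$ are i.i.d.\ uniform on $[0,1]^d$. The errors $\epsilon_{ij}$ are i.i.d.\ with mean zero. The three families are mutually independent.
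\end{assumption}

\begin{assumption}[Smoothness]\label{asp:smooth}
One of (H), (S) and (HS) holds.
\end{assumption}

Condition (H) with $\beta=2$ is the usual setting for local linear smoothing, and (S) is the setting of \citet{CY10}. Condition (HS) interpolates between the two literatures.

\begin{assumption}[Moments]\label{asp:moment}
For the exponent $p>2+1/\rho$ in \eqref{eq:tau}, $\sup_t\E|X(t)|^{2p}\le L$ and $\E|\epsilon_{11}|^{2p}\le L$.
\end{assumption}

For twice differentiable covariances on $[0,1]^2$, any moment of order greater than six suffices. Neither the process nor the noise has to be Gaussian.

\begin{theorem}[Convergence rate]\label{thm:upper}
Under Assumptions \ref{asp:noise}--\ref{asp:moment}, the estimator of Algorithm \ref{alg:main} satisfies
\[
\E\|\widehat C-C\|^2\lesssim r_{n,m}.
\]
\end{theorem}

No estimator does better, even in the Gaussian case.

\begin{theorem}[Lower bound]\label{thm:lower}
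Let the errors be $N(0,\sigma^2)$ with fixed $\sigma>0$. In each of the cases (H), (S) and (HS),
\[
\inf_{\widehat C}\ \sup_X\ \E\|\widehat C-C\|^2\gtrsim r_{n,m},
\]
where $X$ ranges over the centered Gaussian processes that satisfy Assumptions \ref{asp:smooth} and \ref{asp:moment}.
\end{theorem}

The parameter $\kappa$ measures the price of the second argument of $C$. The value $\kappa=0$ corresponds to univariate regression and $\kappa=1$ to bivariate regression. In the most favorable case (S), we have $\kappa=0$ and $r_{n,m}\asymp(nm)^{-2\alpha/(2\alpha+d)}+n^{-1}$. The covariance is then exactly as hard to estimate as the mean. In the least favorable case (H), we have $\kappa=s/(1+s)$. This is below one for every $\beta$ and $d$, so the bivariate rate is never optimal for bounded $m$. Table \ref{tab:rates} compares the rates.

\begin{table}[htbp]
\centering
\begin{tabular}{c|ccc}
\hline\hline
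& (H), $\beta=2$ & (H), general $\beta$ & (S)\\
\hline
&&&\\[-10pt]
Minimax rate (this paper) & $n^{-12/17}$ & $n^{-\frac{2\beta(\beta+1)}{2\beta^2+4\beta+1}}$ & $n^{-\frac{2\alpha}{2\alpha+1}}$\\[4pt]
Earlier upper bound & $n^{-2/3}$ & $n^{-\frac{\beta}{\beta+1}}$ & $(\log n/n)^{\frac{2\alpha}{2\alpha+1}}$\\[4pt]
Univariate lower bound & $n^{-4/5}$ & $n^{-\frac{2\beta}{2\beta+1}}$ & $n^{-\frac{2\alpha}{2\alpha+1}}$\\[3pt]
\hline
\end{tabular}
\caption{Squared $L^2$ risk for $d=1$ and bounded $m$}\label{tab:rates}
\end{table}

Comparing the three terms of \eqref{eq:rate} gives the transition from sparse to dense sampling. It has three phases, whereas the classical rate has two.

\begin{corollary}\label{cor:two}
Under (H) with $d=1$ and $\beta=2$, the minimax risk is of order $(nm^2)^{-12/17}$ for $m\le n^{2/13}$, of order $(nm)^{-4/5}$ for $n^{2/13}\le m\le n^{1/4}$, and of order $n^{-1}$ for $m\ge n^{1/4}$.
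\end{corollary}

A sharper analysis of the usual estimators cannot deliver these rates. Call an estimator a \emph{linear smoother} if it has the form
\[
w_0+\sum_i\sum_{j<j'}w_{ijj'}\,Y_{ij}Y_{ij'},
\]
where the functions $w_0,w_{ijj'}\in L^2([0,1]^{2d})$ may depend on all the times but not on the responses. This class contains local polynomial, penalized spline and kernel ridge smoothers whose tuning does not depend on the responses.

\begin{theorem}[Linear smoothers]\label{thm:linear}
In the setting of Theorem \ref{thm:lower}, case (H), every linear smoother satisfies $\sup_X\E\|\widehat C-C\|^2\gtrsim N^{-s/(s+1)}$.
\end{theorem}

For $d=1$ and $\beta=2$, linear smoothers are therefore suboptimal by a power of $n$ whenever $m\le n^{1/4-\delta}$ with $\delta>0$.

\begin{remark}
Several ingredients have classical antecedents. The trace bound in Lemma \ref{lem:smooth} is the mechanism behind the fast eigenvalue decay of smooth positive definite kernels \citep{Reade83}. The bound ``nuclear norm times noise level'' is the slow-rate inequality of \citet{KLT11}. Blockwise thresholding by operator norm was used for bandable covariance matrices by \citet{CY12}. The gap between linear and nonlinear estimators parallels the one over Besov bodies \citep{DJ98}, with singular values in place of wavelet coefficients.
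\end{remark}

\section{Extension to Unknown Nuisance Parameters}\label{sec:ext}

Throughout this section we work under (H).

\subsection{Unknown Mean and Design Density}

Let $X$ have mean $\mu\in\calH^\beta(L)$, and let the times have a density $g\in\calH^\beta(L)$ with $g\ge1/L$.

\paragraph{Estimation.}
Algorithm \ref{alg:main} now targets $K=(g\otimes g)(C+\mu\otimes\mu)$, which is again smooth and positive semidefinite. Call its output $\widehat K$. Let $P(\cdot,\cdot)$ be the projection kernel of the largest $V_a$ with $J_a\le(nm)^{1/(2s+1)}$. Estimate $g$ and $\eta=g\mu$ by
\[
\widehat g=\frac1{nm}\sum_{i,j}P(\cdot,T_{ij}),\qquad \widehat\eta=\frac1{nm}\sum_{i,j}P(\cdot,T_{ij})Y_{ij}.
\]
Clip $\widehat K$, $\widehat\eta$ and $\widehat g$ pointwise to $[-2L^4,2L^4]$, $[-L^2,L^2]$ and $[1/L,L]$, respectively. Then set $\widehat C=(\widehat K-\widehat\eta\otimes\widehat\eta)/(\widehat g\otimes\widehat g)$.

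\paragraph{Asymptotic result.}
The two unknown functions do not change the rate.

\begin{theorem}\label{thm:mean}
Let Assumptions \ref{asp:noise}--\ref{asp:moment} hold in case (H), with the mean and density described above. Then $\E\|\widehat C-C\|^2\lesssim r_{n,m}$.
\end{theorem}

\subsection{Unknown Smoothness}

Return to the centered uniform model, with $n\ge2$. Suppose we know only that $\beta\in[\beta_0,\beta_1]$, where $\beta_0>0$. Take $q\ge\beta_1$ and $p>2+2d/\beta_0$.

\paragraph{Estimation.}
Discard observations if necessary so that $m\le\lceil n^{d/(2\beta_0)}\rceil$. On the first half of the curves, run Algorithm \ref{alg:main} for each smoothness $\beta_0+k/\log N$, $k=0,1,\dots$, that does not exceed $\beta_1$. Let $e_1,\dots,e_R$ be an orthonormal basis of the span of the outputs. Let $\widehat c_k$ be the average of $e_k(T_{ij},T_{ij'})Y_{ij}Y_{ij'}$ over the remaining curves and all $j\ne j'$. Set $\widehat C=\sum_k\widehat c_ke_k$.

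\paragraph{Asymptotic result.}
Adaptation costs at most an additive, nearly parametric term.

\begin{theorem}\label{thm:adapt}
Under Assumptions \ref{asp:noise}--\ref{asp:moment} in case (H), $\E\|\widehat C-C\|^2\lesssim r_{n,m}+(\log n)/n$ uniformly over $\beta\in[\beta_0,\beta_1]$.
\end{theorem}

The additional term is negligible whenever $m\le n^{1/(2s)-\delta}$ with $\delta>0$.

\section{Concluding Remarks}

Estimating a smooth covariance function from sparse data is strictly easier than bivariate regression. Under H\"older smoothness alone, it is also strictly harder than univariate regression. Sieve projections with block-specific nuclear-norm penalties attain the exact rate. Our results concern integrated squared error. They require somewhat more than the four moments that suffice for linear smoothers, and a uniform or smooth design density. We have not optimized constants or run numerical experiments, so the size of the gain in moderate samples remains to be studied.

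\newpage
\appendix
\begin{center}{\LARGE APPENDIX}\end{center}

\section{Proof}

\subsection{Proofs of main results}

\subsubsection{Proof of Theorem \ref{thm:upper}}

We prove a slightly more general statement, which is needed for Theorem \ref{thm:mean}. Let $X$ have an arbitrary mean, and let the times have a density $g\le L$. Put
\[
K(t,t')=g(t)g(t')\,\E[X(t)X(t')],\qquad \xi_a=\int\phi_a\,gX,\qquad \Theta_{ab}=\E[\xi_a\xi_b^\top].
\]
Thus the $\Theta_{ab}$ are the blocks of $K$. Let $K_a$ be the projection of $K$ onto $V_a\otimes V_a$, and let $\widehat K$ be the output of Algorithm \ref{alg:main}. We show that $\E\|\widehat K-K\|^2\lesssim r_{n,m}$ whenever, for all $a\ge0$,
\begin{equation}\label{eq:blocks}
\tr\Theta_{aa}\lesssim J_a^{-2\rho}\qquad\text{and}\qquad\norm{K-K_a}^2\lesssim J_a^{-2s}.
\end{equation}
In the setting of the theorem $K=C$, and Lemma \ref{lem:smooth} gives \eqref{eq:blocks}.

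Positive semidefiniteness enters through the bound
\begin{equation}\label{eq:nuclear}
\norm{\Theta_{ab}}_*\le\E\,|\xi_a||\xi_b|\le(\tr\Theta_{aa}\,\tr\Theta_{bb})^{1/2}\lesssim\nu_{ab}.
\end{equation}
Removing negative eigenvalues is a projection onto a closed convex set containing $K$, so it cannot increase the error. Write $J=J_{\bar a}$, and note that $\tau_{ab}^{2-p}v_{ab}=\tau_{ab}\nu_{ab}$. By Parseval's identity, symmetry, \eqref{eq:blocks}, \eqref{eq:nuclear} and Lemmas \ref{lem:noise} and \ref{lem:soft},
\[
\E\|\widehat K-K\|^2\lesssim J^{-2s}+\frac1n+\frac{J}{nm}+\sum_{a\le b\le\bar a}R_{ab},\qquad
R_{ab}=\min\Big\{J_a\tau_{ab}^2+\frac{J_aJ_b}{N},\ \tau_{ab}\nu_{ab}\Big\}.
\]
The first three terms are $O(r_{n,m})$ by the choice of $\bar a$. It remains to bound the sum. Put $\theta=1/(p-1)$. The condition $p>2+1/\rho$ is equivalent to
\[
\delta:=\rho(1-\theta)-\theta>0 .
\]

\emph{Blocks with $J_a\le n$.} Define $A_b=(N/J_b^{1+2\rho})^{1/(2+2\rho)}$ and $x=(J_a/A_b)^{1+\rho}$. Then $x=J_a\sqrt{J_b/N}/\nu_{ab}$, and \eqref{eq:tau} gives
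\[
\tau_{ab}=\sqrt{J_b/N}\;x^{\theta},\qquad
\tau_{ab}\nu_{ab}=\frac{J_aJ_b}{N}\,x^{\theta-1}=\frac{A_bJ_b}{N}\Big(\frac{J_a}{A_b}\Big)^{-\delta}.
\]
If $J_a\le A_b$, then $x\le1$ and $R_{ab}\le2J_aJ_b/N$. If $J_a>A_b$, we use $R_{ab}\le\tau_{ab}\nu_{ab}$. Both bounds are geometric in $a$. For fixed $b$, these blocks therefore contribute at most a constant times
\[
\frac{A_bJ_b}{N}=\Big(\frac{J_b}{N^{1+2\rho}}\Big)^{1/(2+2\rho)}.
\]
This grows geometrically in $b$, and $J_b\le J_*:=N^{1/(2s+1+\kappa)}$. By the definition of $\kappa$,
\[
(1+2\rho)(2s+1+\kappa)-1=2s(2+2\rho).
\]
Hence the total contribution is $O(J_*^{-2s})=O(r_{n,m})$.

\emph{Blocks with $J_a>n$.} Here $v_{ab}=n^{1-p}(J_aJ_b/m^2)^{p/2}$. Since $p\theta=1+\theta$,
\[
\tau_{ab}\nu_{ab}=v_{ab}^\theta\,\nu_{ab}^{1-\theta}=\frac{(J_aJ_b)^{(1-\theta)/2-\delta}}{n\,m^{1+\theta}}\le\frac{\sqrt{J_aJ_b}}{nm}.
\]
Summing over $a,b\le\bar a$ gives $O(J/(nm))=O(r_{n,m})$. \hfill$\square$

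\subsubsection{Proof of Theorem \ref{thm:lower}}

It suffices to construct processes satisfying (HS) with $\alpha=\rho d$ and $\beta=sd$, since this covers all three cases. We bound the risk below by each term of $r_{n,m}$ in turn.

We use Assouad's lemma \citep[Section 2.7]{Tsy09} in the following form. Let laws be indexed by $\omega\in\{\pm1\}^R$. Suppose that changing one sign gives Kullback--Leibler divergence at most $1/2$. Then any statistics $\widehat\omega_k$ satisfy $\max_\omega\E\sum_k(\widehat\omega_k-\omega_k)^2\ge R/4$.

Fix a nonzero $C^\infty$ function supported in the open unit cube. Let $A\le B$ be $d$th powers of integers. Divide $Q_1=[0,1/2]^d$ into $A$ congruent cubes and $Q_2=[1/2,1]^d$ into $B$ congruent cubes. Let $f_1,\dots,f_A$ and $h_1,\dots,h_B$ be copies of the fixed function rescaled to these cubes, with unchanged height. These bumps have disjoint supports, and $\norm{f_k}^2\asymp1/A$ and $\norm{h_l}^2\asymp1/B$. We need two standard facts. Both follow by computing derivatives of integer order and interpolating.
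\begin{itemize}
\item[(F1)] Consider a linear combination of distinct bumps, or of distinct tensor products of two bumps, from grids with at most $M$ cells. If its coefficients are $O(M^{-s})$, then it lies in $\calH^\beta(O(1))$.
\item[(F2)] $\norm{\sum_lc_lh_l}_{H^\alpha}^2\lesssim B^{2\rho-1}\sum_lc_l^2$, and likewise for the $f_k$ with $A$ in place of $B$.
\end{itemize}
Below, $\zeta,\zeta_1,\zeta_2,\dots$ are independent standard normal variables and $c_0>0$ is a small constant. Each process we construct has variance $O(c_0^2)$ at every point, so it satisfies Assumption \ref{asp:moment}.

\paragraph{The first term.}
Let $b_0=\lceil N^{1/(d(2s+1+\kappa))}\rceil$, $B=b_0^d$ and $A=\lfloor b_0^\kappa\rfloor^d$. Then $A\asymp B^\kappa$, and
\begin{equation}\label{eq:AB}
A^{1+2\rho}\le B^{2(s-\rho)},\qquad AB^{2s+1}\asymp N .
\end{equation}
For $\omega\in\{\pm1\}^{A\times B}$, let
\[
X_\omega=c_0\sum_{k\le A}\zeta_k\Big(A^{-\rho}f_k+A^\rho B^{-s}\sum_{l\le B}\omega_{kl}h_l\Big).
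\]
Its covariance $C_\omega$ is given by
\begin{align*}
c_0^{-2}C_\omega={}&A^{-2\rho}\sum_kf_k\otimes f_k+B^{-s}\sum_{k,l}\omega_{kl}(f_k\otimes h_l+h_l\otimes f_k)\\
&+A^{2\rho}B^{-2s}\sum_{l,l'}(\omega^\top\omega)_{ll'}\,h_l\otimes h_{l'} .
\end{align*}
Since $2\rho\ge s$, the coefficients of the first sum are at most $A^{-s}$. By \eqref{eq:AB}, those of the third sum are at most $A^{1+2\rho}B^{-2s}\le B^{-2\rho}\le B^{-s}$ in absolute value. So (F1) gives $C_\omega\in\calH^\beta(O(c_0^2))$. By (F2) and \eqref{eq:AB},
\[
\E\norm{X_\omega}_{H^\alpha}^2\lesssim c_0^2\big(1+A^{1+2\rho}B^{2\rho-2s}\big)\lesssim c_0^2 .
\]
Hence (HS) holds when $c_0$ is small.

Now change one sign $\omega_{kl}$, and let $\Delta$ be the resulting change in $C_\omega$. Two coefficients of the second sum change. In $\omega^\top\omega$, only the off-diagonal entries of row and column $l$ change, each by $\pm2$. The bumps have disjoint supports, so $\Delta(t,t)=0$ for all $t$. Moreover,
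\[
\norm{\Delta}^2\lesssim c_0^4\Big(\frac{B^{-2s}}{AB}+\frac{A^{4\rho}B^{-4s}}{B}\Big)\lesssim\frac{c_0^4}{AB^{2s+1}}\asymp\frac{c_0^4}{N}.
\]
The second step uses $A^{4\rho+1}\le B^{4(s-\rho)}\le B^{2s}$.

Given its times, the data from one curve are Gaussian. Under the two hypotheses the covariance matrices satisfy $S,S'\succeq\sigma^2I$. The sum of the two Kullback--Leibler divergences between these laws is
\[
\tfrac12\tr\big(S'^{-1}(S-S')S^{-1}(S-S')\big)\le\frac{\norm{S-S'}_F^2}{2\sigma^4}.
\]
Since $\Delta$ vanishes on the diagonal, averaging over the times gives $\E\norm{S-S'}_F^2=m(m-1)\norm{\Delta}^2$. The divergence for $n$ curves is therefore $O(c_0^4)$, which is at most $1/2$ for small $c_0$.

For any estimator, let $\widehat\omega_{kl}$ be the coefficient of $c_0^2B^{-s}f_k\otimes h_l$ in its orthogonal projection onto that function. Bessel's inequality gives
\[
\|\widehat C-C_\omega\|^2\gtrsim\frac{B^{-2s}}{AB}\sum_{k,l}(\widehat\omega_{kl}-\omega_{kl})^2 .
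\]
By Assouad's lemma with $R=AB$, the maximal risk is at least a constant times $B^{-2s}\asymp N^{-2s/(2s+1+\kappa)}$.

\paragraph{The second term.}
Take $B\asymp(nm)^{1/(2s+1)}$ and
\[
X_\omega=c_0\zeta\Big(1+B^{-s}\sum_l\omega_lh_l\Big),\qquad\omega\in\{\pm1\}^B .
\]
By (F1), (F2) and $\rho\le s$, condition (HS) holds for small $c_0$. Revealing the value of $\zeta$ for each curve can only increase the divergence. Changing one sign therefore gives divergence $O(c_0^2\,nm\,B^{-2s-1})=O(c_0^2)$. On $Q_1\times Q_2$ we have $C_\omega(t,t')=c_0^2(1+B^{-s}\sum_l\omega_lh_l(t'))$. Apply Bessel's inequality with the functions $\mathbf 1_{Q_1}\otimes h_l$, and then Assouad's lemma. The maximal risk is at least a constant times $B^{-2s}\asymp(nm)^{-2s/(2s+1)}$.

\paragraph{The third term.}
Let $X$ be constant in $t$, with variance $c_0^2$ or $c_0^2(1+n^{-1/2})$. Even if the $X_i$ are observed exactly, the divergence between the two laws is at most $1/2$. The covariances are at squared distance $c_0^4/n$. Assouad's lemma with $R=1$ gives a lower bound of order $1/n$. \hfill$\square$

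\subsubsection{Proof of Theorem \ref{thm:linear}}

Use the bumps above with $A=B\asymp N^{1/(2s+2)}$. Put $\lambda=c_0^2B^{-s}$ and
\[
X=\sqrt\lambda\,\zeta\Big(\sum_k\omega_kf_k+\sum_l\omega'_lh_l\Big).
\]
By (F1), condition (H) holds for every choice of signs. We average the risk over independent uniform signs. The coefficient of $\lambda f_k\otimes h_l$ in $C$ is $\chi=\omega_k\omega_l'$. A linear smoother estimates it by
\[
\widehat\chi=u_0+\sum_eu_eY_{ij}Y_{ij'},
\]
where $e=(i,j,j')$ with $j<j'$, and the weights depend only on the times.

Condition on the times. The variables $\chi$ and $\epsilon_{ij}\epsilon_{ij'}/\sigma^2$ are centered and orthonormal. We have $\E[\widehat\chi\,\epsilon_{ij}\epsilon_{ij'}]=\sigma^4u_e$ and $\E[\widehat\chi\chi]=\sum_eu_ez_e$, where
\[
z_e=\lambda\big(f_k(T_{ij})h_l(T_{ij'})+h_l(T_{ij})f_k(T_{ij'})\big).
\]
Bessel's inequality and minimization over the weights give
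\[
\E(\widehat\chi-\chi)^2\ge\Big(\sum_eu_ez_e-1\Big)^2+\sigma^4\sum_eu_e^2\ge\Big(1+\sigma^{-4}\sum_ez_e^2\Big)^{-1}.
\]
Averaged over the times, $\E\sum_ez_e^2\lesssim N\lambda^2/B^2\lesssim1$. Jensen's inequality then shows that $\E(\widehat\chi-\chi)^2\gtrsim1$ unconditionally. There are $B^2$ pairs $(k,l)$. The functions $\lambda f_k\otimes h_l$ are orthogonal, with squared norms of order $\lambda^2/B^2$. So the average risk is at least a constant times $\lambda^2\asymp N^{-s/(s+1)}$. \hfill$\square$

\subsubsection{Proof of Theorem \ref{thm:mean}}

The kernel $K$ lies in $\calH^\beta(O(1))$, so Lemma \ref{lem:smooth}(i) gives \eqref{eq:blocks}. The proof of Theorem \ref{thm:upper} yields $\E\|\widehat K-K\|^2\lesssim r_{n,m}$.

Let $J\asymp(nm)^{1/(2s+1)}$ be the resolution used for $\widehat\eta$. Its squared bias is $O(J^{-2s})$, because $g\mu\in\calH^\beta(O(1))$. Conditioning on the curves bounds its integrated variance by $\E\norm{gX}^2/n+O(J/(nm))$. Hence $\E\|\widehat\eta-\eta\|^2\lesssim r_{n,m}$. The same argument with $Y_{ij}\equiv1$ applies to $\widehat g$.

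Clipping does not increase these errors. On the clipped ranges, the map $(k,y,y',z,z')\mapsto(k-yy')/(zz')$ is Lipschitz. Since $C=(K-\eta\otimes\eta)/(g\otimes g)$, the claim follows. \hfill$\square$

\subsubsection{Proof of Theorem \ref{thm:adapt}}

Since $\kappa<1$, we have $r_{n,m}\asymp1/n$ for $m\ge n^{1/(2s)}$. Discarding observations therefore does not change the order of $r_{n,m}$, and afterwards $R\lesssim\log n$.

Let $\beta'$ be the largest grid point not exceeding $\beta$. Then $C\in\calH^{\beta'}(O(1))$. The exponents in \eqref{eq:rate} are Lipschitz in $\beta$, and $\beta-\beta'\le1/\log N$. So the rates for $\beta$ and $\beta'$ agree up to a constant. The constants in Theorem \ref{thm:upper} are uniform on $[\beta_0,\beta_1]$, because $\delta$ in its proof is bounded away from zero. The expected squared distance from $C$ to the span of the $e_k$ is thus $O(r_{n,m})$.

Given the first half of the curves, $\widehat c_k$ is unbiased for $\langle C,e_k\rangle$. By Jensen's inequality, its variance is at most a constant times $n^{-1}\E[e_k(T_{n1},T_{n2})^2Y_{n1}^2Y_{n2}^2]\lesssim n^{-1}$. Estimating the $R$ coefficients adds $O(R/n)$ to the risk. \hfill$\square$

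\subsection{Auxiliary lemmas}

We keep the notation of the proof of Theorem \ref{thm:upper}.

\begin{lemma}\label{lem:smooth}
(i) If $K\in\calH^\beta(O(1))$ and $q\ge\beta$, then \eqref{eq:blocks} holds with $2\rho=s=\beta/d$.

(ii) If $g\equiv1$, $\E\norm{X}_{H^\alpha}^2\le L$ and $q\ge\alpha$, then \eqref{eq:blocks} holds with $\rho=s=\alpha/d$.
\end{lemma}

Under (HS), take the trace bound from (ii) and the approximation bound from (i).

\paragraph{Proof.}
(i) On each product of two dyadic cubes of side $2^{-a}$, the kernel $K$ is within $O(2^{-a\beta})$ of a Taylor polynomial of degree less than $q$. The resulting piecewise polynomial lies in $V_a\otimes V_a$. This proves the second bound.

The first bound is immediate for $a=0$. For $a\ge1$, the space $V_a\ominus V_{a-1}$ has an orthonormal basis of $O(J_a)$ functions $\psi$ with two properties. Each $\psi$ is supported in one dyadic cube of side $2^{1-a}$, and each is orthogonal to all polynomials of degree less than $q$. Subtracting a Taylor polynomial from $K$ gives
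\[
\langle K,\psi\otimes\psi\rangle\lesssim2^{-a\beta}\Big(\int|\psi|\Big)^2\lesssim2^{-a\beta}J_a^{-1}.
\]
Summing over the basis gives $\tr\Theta_{aa}\lesssim2^{-a\beta}=J_a^{-\beta/d}$.

(ii) Let $P_a$ be the projection onto $V_a$. For $\alpha\le q$, we have $\norm{f-P_af}\lesssim2^{-a\alpha}\norm{f}_{H^\alpha}$. This follows from the Bramble--Hilbert lemma and interpolation \citep[Chapters 4 and 14]{BS08}. Hence $\tr\Theta_{00}\le\E\norm X^2\lesssim1$, and for $a\ge1$,
\[
\tr\Theta_{aa}\le\E\norm{X-P_{a-1}X}^2\lesssim J_a^{-2\alpha/d}.
\]
Also $K-K_a=\E[X\otimes X-P_aX\otimes P_aX]$. Therefore $\norm{K-K_a}\le2\,\E\norm{X}\norm{X-P_aX}\lesssim J_a^{-\alpha/d}$. \hfill$\square$

\begin{lemma}\label{lem:noise}
We can write $\widetilde\Theta_{ab}=\Theta_{ab}+F_{ab}+E_{ab}$, where
\[
\sum_{a,b\le\bar a}\E\norm{F_{ab}}_F^2\lesssim\frac1n+\frac{J_{\bar a}}{nm},
\]
and, for $a\le b$,
\[
\E\norm{E_{ab}}_F^2\lesssim\frac{J_aJ_b}{N},\qquad\E\norm{E_{ab}}_p^p\lesssim v_{ab}.
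\]
\end{lemma}

\paragraph{Proof.}
We use two published inequalities, valid for $p\ge2$ with constants depending only on $p$. First, martingale differences $d_j$ in a Hilbert space satisfy
\begin{equation}\label{eq:burk}
\Big(\E\Big|\sum_jd_j\Big|^p\Big)^{2/p}\lesssim\sum_j(\E|d_j|^p)^{2/p}.
\end{equation}
This is Burkholder's inequality \citep{Burk91} combined with Minkowski's inequality. Second, independent centered random matrices $Z_i$ satisfy the noncommutative Rosenthal inequality \citep{JX08}:
\begin{equation}\label{eq:ros}
\E\Big\|\sum_iZ_i\Big\|_p^p\lesssim\tr\Big[\Big(\sum_i\E Z_iZ_i^\top\Big)^{p/2}\Big]+\tr\Big[\Big(\sum_i\E Z_i^\top Z_i\Big)^{p/2}\Big]+\sum_i\E\norm{Z_i}_p^p .
\end{equation}

\emph{Decomposition.} Consider one curve and drop the index $i$. Put $W_j^a=\phi_a(T_j)Y_j-\xi_a$. Given $X$, the vectors $(W_j^a)_{a\le\bar a}$ are i.i.d.\ over $j$ and centered. The contribution of this curve to $n\widetilde\Theta_{ab}$ is
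\[
\xi_a\xi_b^\top+\frac1m\sum_j\big(W_j^a\xi_b^\top+\xi_aW_j^{b\top}\big)+D,\qquad
D=\frac1{m(m-1)}\sum_{j\ne j'}W_j^aW_{j'}^{b\top}.
\]
Let $E_{ab}$ be the average of $D$ over the curves. Let $F_{ab}$ be the average of the other terms, minus $\Theta_{ab}$.

\emph{The term $F$.} Let $\xi$ and $W_j$ stack the levels $a\le\bar a$. Then $|\xi|\le\norm{gX}$ and $\sum_{a\le\bar a}|\phi_a|^2\lesssim J_{\bar a}$. The matrices $W_j\xi^\top$ are centered and uncorrelated across $j$ and across curves. Hence
\[
\sum_{a,b}\E\norm{F_{ab}}_F^2\lesssim\frac{\E|\xi|^4}{n}+\frac{\E|W_1|^2|\xi|^2}{nm}
\lesssim\frac1n+\frac{J_{\bar a}\,\E[Y_1^2\norm{gX}^2]}{nm}\lesssim\frac1n+\frac{J_{\bar a}}{nm}.
\]

\emph{Second moments of $D$.} Group the terms of $D$ by the unordered pair $\{j,j'\}$. For two different pairs, some index occurs in only one of them, so their cross term in $\E DD^\top$ vanishes. Within a pair, use $(G+G')(G+G')^\top\preceq2GG^\top+2G'G'^\top$. This gives
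\[
\E DD^\top\preceq\frac2{m(m-1)}\E\big[|W_2^b|^2\,W_1^aW_1^{a\top}\big]
\preceq O\Big(\frac{J_b}{m^2}\Big)\E\big[Y_1^2Y_2^2\,\phi_a(T_1)\phi_a(T_1)^\top\big]
\preceq O\Big(\frac{J_b}{m^2}\Big)I .
\]
In the second step we conditioned on $X$ and bounded covariances by second moments. In the third we used $\E[Y_1^2Y_2^2\mid T_1]\lesssim1$ and $g\le L$. In the same way, $\E D^\top D\preceq O(J_a/m^2)I$. Taking a trace gives $\E\norm{E_{ab}}_F^2\lesssim J_aJ_b/N$.

\emph{The $p$th moment of $D$.} Condition on $X$, and put $y=\E[|Y_1|^p\mid X]^{1/p}$. The conditional $L^p$ norm of $W_j^a$ is $O(\sqrt{J_a}\,y)$. By \eqref{eq:burk}, that of $S_j^a=\sum_{j'<j}W_{j'}^a$ is $O(\sqrt{mJ_a}\,y)$. Now
\[
m(m-1)D=\sum_j\big(S_j^aW_j^{b\top}+W_j^aS_j^{b\top}\big)
\]
is a sum of martingale differences, and in each product the two factors are conditionally independent. A second application of \eqref{eq:burk} gives
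\[
\E[\norm{D}_F^p\mid X]\lesssim(J_aJ_b/m^2)^{p/2}y^{2p}.
\]
Since $\E y^{2p}\le\E|Y_1|^{2p}\lesssim1$ and $\norm D_p\le\norm D_F$, we obtain $\E\norm D_p^p\lesssim(J_aJ_b/m^2)^{p/2}$.

Finally, apply \eqref{eq:ros} to the $n$ independent copies of $D/n$:
\[
\E\norm{E_{ab}}_p^p\lesssim J_a\Big(\frac{J_b}N\Big)^{p/2}+J_b\Big(\frac{J_a}N\Big)^{p/2}+n^{1-p}\Big(\frac{J_aJ_b}{m^2}\Big)^{p/2}.
\]
For $a\le b$, the second term is at most the first. The third equals the first times $(J_a/n)^{p/2-1}$. The sum is therefore $O(v_{ab})$. \hfill$\square$

\begin{lemma}\label{lem:soft}
Let $\calS_\tau(Z)=\arg\min_\Gamma\norm{Z-\Gamma}_F^2+2\tau\norm\Gamma_*$, where $\tau>0$. For $p\ge2$ and matrices $\Theta,E,F$ with $k$ rows,
\[
\norm{\calS_\tau(\Theta+E+F)-\Theta}_F^2\le3\norm F_F^2+3\min\big\{k\tau^2+\norm E_F^2,\ \ 2\tau\norm\Theta_*+\tau^{2-p}\norm E_p^p\big\}.
\]
\end{lemma}

\paragraph{Proof.}
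The map $\calS_\tau$ replaces each singular value $\sigma_l$ by $(\sigma_l-\tau)_+$. Hence $\norm{\calS_\tau(Z)-Z}_F^2\le k\tau^2$, which gives the first bound.

For the second bound, write $E=E_0+E_1$ with $E_1=\calS_\tau(E)$. Then $\norm{E_0}_{\op}\le\tau$, and
\[
\norm{E_1}_F^2=\sum_l(\sigma_l(E)-\tau)_+^2\le\tau^{2-p}\norm E_p^p .
\]
Put $\Gamma=\calS_\tau(\Theta+E_0)$ and $G=\Theta+E_0-\Gamma$. Then $\norm G_{\op}\le\tau$ and $\langle G,\Gamma\rangle=\tau\norm\Gamma_*$, so
\[
\norm{\Gamma-\Theta}_F^2=\langle E_0-G,\Gamma-\Theta\rangle=\langle E_0,\Gamma\rangle-\tau\norm\Gamma_*+\langle G-E_0,\Theta\rangle\le2\tau\norm\Theta_* .
\]
As a proximal map, $\calS_\tau$ is $1$-Lipschitz in the Frobenius norm. Thus $\norm{\calS_\tau(\Theta+E+F)-\Gamma}_F\le\norm{E_1}_F+\norm F_F$. The triangle inequality completes the proof. \hfill$\square$

\end{document}
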